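\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\A}{{\cal A}}
\newcommand{\cR}{{\cal R}}
\newcommand{\bL}{{\bf L}}
\newcommand{\bM}{{\bf M}}
\newcommand{\bR}{{\bf R}}
\newcommand{\br}{{\bf r}}
\newcommand{\tU}{\widetilde U}
\newcommand{\tL}{\widetilde L}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\finproof}{{\hfill\rule{5pt}{5pt}}\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf The center of the elliptic $sl(N)$ algebra\\[2mm]
and the deformed ${\cal W}_N$ algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

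\begin{abstract}
We determine the center of the completed elliptic algebra $\A_{q,p}(\widehat{sl}(N)_c)$ at every level $c$, for $q$ not a root of unity and $p$ formal. At $c=-N$ it is a completed polynomial algebra in the modes of $N-1$ traces of Lax matrices. Its Poisson structure is the full $q$-deformed ${\cal W}_N$ algebra, lower-spin $\delta$-terms included. When $q^{2(c+N)}$ is any other root of unity, the center is freely generated by explicit cyclic traces. In all remaining cases it is trivial. The critical case follows from a description of the center of $U_q(\widehat\g)$, valid for every simple $\g$, which proves the conjecture of Frenkel and Reshetikhin for the completion by degree.
\end{abstract}

\section{Introduction}

The elliptic algebra $\A_{q,p}(\widehat{sl}(2)_c)$ was proposed in \cite{FIJKMY}. Its extension to $sl(N)$ and its interpretation as a twisted quantum affine algebra are due to \cite{JKOS}, following work of Fr\o nsdal. Avan, Frappat, Rossi and Sorba \cite{AFRS} proved that a trace $t(z)$ of Lax matrices is central at $c=-N$, and obtained quadratic Poisson brackets for it. They left two questions open: which other central elements exist, and whether the lower-spin $\delta$-terms of the $q$-${\cal W}_N$ algebra of \cite{FR1} can be recovered.

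Avan, Frappat and Ragoucy \cite{AFR} later constructed central traces $t^{(k)}(z)$ for all $k<N$. Their brackets are again purely quadratic, and the $\delta$-terms for general $N$ are stated there as an open problem. Related commutative subalgebras and central elements are studied in \cite{AFR2,HLZ}. These works construct central elements, and we know of none that determines the center.

The situation is similar in the trigonometric case. For affine Lie algebras the critical center is given by the Feigin--Frenkel theorem \cite{FF}. For $U_q(\widehat\g)$, central elements were found by Reshetikhin and Semenov-Tian-Shansky \cite{RS}, and Ding and Etingof \cite{DE} showed that they generate the singular vectors of a generic Verma module. Frenkel and Reshetikhin \cite{FR1,FR2} computed the Poisson algebra they generate for $sl(N)$, and conjectured that the whole center is the $q$-deformed classical ${\cal W}$-algebra. Explicit formulae in type $A$ are given in \cite{FJMR,JLM}. The center of the related $h$-adic quantum vertex algebra in type $A$ is described in \cite{KM}.

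Here we answer both questions of \cite{AFRS}. Every central element of the completed elliptic algebra at $c=-N$ is, in a unique way, a series in the modes of $t^{(1)},\dots,t^{(N-1)}$. The Poisson bracket is that of \cite{FR1}, with all its $\delta$-terms. We also find the center at every other level (Theorem \ref{main}). The main step is the corresponding result for $U_q(\widehat\g)$ at the critical level, with $\g$ an arbitrary simple Lie algebra (Theorems \ref{center} and \ref{poisson}).

As in Kac's treatment of Laplace operators \cite{Kac}, we study a central element term by term through Verma modules. By \cite{DE}, its leading term is a combination of leading terms of known elements, with rational functions of the highest weight as coefficients. The new point is that these functions have no poles and are Weyl invariant. To exclude poles we compute a Jacobian of $q$-characters in two ways and obtain two coprime answers.

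The paper is organized as follows. Sect.~\ref{s2} contains the definitions and the published results that we use. Sect.~\ref{s3} determines the critical center of $U_q(\widehat\g)$ and its Poisson structure, and Sect.~\ref{s4} treats the other levels. The elliptic results are in Sect.~\ref{s5}. They rest on an embedding of the elliptic algebra, which is constructed in Appendices A and B.

\section{Notations and basic definitions}\label{s2}

Throughout, $q=e^\hbar\in\CC^\times$ is not a root of unity, $q^a=e^{a\hbar}$, $[n]=(q^n-q^{-n})/(q-q^{-1})$ and $\delta(x)=\sum_{n\in\ZZ}x^n$. The level $c$ is a complex number and $\gamma=q^c$.

\subsection{The elliptic $R$-matrix}

Let $p=s^N$, $\omega=e^{2i\pi/N}$, $g=\sum_j\omega^je_{jj}$ and $h=\sum_je_{j,j+1}$, with $j\in\ZZ_N$. For small $s\ne0$, Belavin's matrix $\br(x)$ \cite{Bel} is the unique meromorphic function on $\CC^\times$ that commutes with $g\otimes g$ and $h\otimes h$, has no poles except simple ones at $x^N\in q^{-2}p^{\ZZ}$, and satisfies
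\begin{equation}\label{bel}
\br(\omega x)=g_1^{-1}\br(x)g_1,\qquad h_1\br(sx)h_1^{-1}=q^{2-2/N}\br(x),\qquad \br(1)=P_{12}.
\end{equation}
Indeed, these conditions fix the coefficient of each $g^ah^b\otimes(g^ah^b)^{-1}$ as a ratio of two theta functions. The kernel of $\br(q^{2/N})$ is $\Lambda^2\CC^N$ \cite{FIR}. We put
\begin{equation}\label{bR}
\bR(x)=q^{\frac1N-1}\nu(x^N)\prod_{k\ge1}\frac{\nu(p^kx^N)}{\nu(p^kx^{-N})}\;\br(x),\qquad
\nu(y)=\exp\Big(-\sum_{n>0}\mu_{11}(n)\frac{y^n}n\Big),
\end{equation}
where
\begin{equation}\label{muA}
\mu_{ij}(n)=(q-q^{-1})\frac{[\min(i,j)n]\,[(N-\max(i,j))n]}{[Nn]},\qquad \mu_{ij}(0)=0.
\end{equation}
Up to a constant change of basis, this is the matrix $\widehat R$ of \cite{AFRS}, whose spectral parameter is $x^{N/2}$. As in \cite{FIJKMY}, we expand it as a power series in $s$ whose coefficients are Laurent series in $x$.

\subsection{The quantum elliptic algebra}

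Set $\eta=q^{c/N}$ and $s^*=s\eta^{-2}$, and let $\bR^*$ be $\bR$ with $s$ replaced by $s^*$. Take generators $\bar L_{ij}[n]$ with $n\equiv j-i$ mod $N$, and form
\[
\bL(\zeta)=\sum_{n\in\ZZ}s^{\max(-n,0)}\bar L[n]\zeta^n,\qquad \bL^-(\zeta)=h\bL(s\zeta)h^{-1}.
\]
Let $A_k$ be the antisymmetrizer of $(\CC^N)^{\otimes k}$. In a product over $k$ auxiliary spaces we write $\zeta_j=q^{(k+1-2j)/N}\zeta$. The algebra $\A=\A_{q,p}(\widehat{sl}(N)_c)$ is the universal $s$-adically complete and separated $\CC[[s]]$-algebra without $s$-torsion in which
\begin{equation}\label{RLL}
\bR_{12}(\zeta/\zeta')\bL_1(\zeta)\bL_2(\zeta')=\bL_2(\zeta')\bL_1(\zeta)\bR^*_{12}(\zeta/\zeta'),\qquad
\Tr A_N\bL_1(\zeta_1)\cdots\bL_N(\zeta_N)=1.
\end{equation}
Any other invertible constant value of the $q$-determinant is reached by rescaling $\bL$. The traces of \cite{AFRS} ($k=1$) and of \cite{AFR} are, with $z=\zeta^N$,
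\begin{equation}\label{tk}
t^{(k)}(z)=\Tr A_k\,\bL_1(\eta^2\zeta_1)\cdots\bL_k(\eta^2\zeta_k)\,\bL_k^-(\zeta_k)^{-1}\cdots\bL_1^-(\zeta_1)^{-1}.
\end{equation}
Their modes lie in a completion of $\A$, defined in Sect.~\ref{s5}.

\subsection{Quantum affine algebras}

Let $\g$ be simple, with nodes $I$, weight lattice $P$, Weyl group ${\sf W}$, highest root $\theta$ and Weyl vector $\rho$. Short roots have squared length $2$. We write $q_\alpha=q^{(\alpha,\alpha)/2}$ and $q_i=q_{\alpha_i}$. The null root is $\delta=\sum a_i\alpha_i$, with $i\in I\cup\{0\}$. An element $\beta=\sum\beta_i\alpha_i$ has degree $\beta_0$ and classical part $\bar\beta=\beta-\beta_0\delta$. Put
\[
\kappa=\tfrac12\sum a_i(\alpha_i,\alpha_i),\qquad \eps=q^{2(c+\kappa)}.
\]
The critical level is $c=-\kappa$, and $\kappa=N$ for $sl(N)$.

Fix an integer $e\ge1$. Let $U=U^-U^0U^+$ be the quantum affine algebra at level $c$, generated by $E_i$, $F_i$ and $K_\mu$ with $\mu\in\frac1eP$. Here $K_i=K_{\alpha_i}$ for $i\in I$, and $K_0=\gamma K_{-\theta}$. We follow the conventions of \cite[Ch.~6]{Jan}, so that $\Delta E_i=E_i\otimes1+K_i\otimes E_i$. For $y\in U^-$ and $x\in U^+$,
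\begin{equation}\label{skew}
[E_i,y]=\frac{K_ir_i(y)-r_i'(y)K_i^{-1}}{q_i-q_i^{-1}},\qquad
[x,F_i]=\frac{r_i(x)K_i-K_i^{-1}r_i'(x)}{q_i-q_i^{-1}}.
\end{equation}
Under the nondegenerate pairing $(y,x)$, and up to a common constant, $r_i,r_i'$ on $U^-$ are adjoint to left and right multiplication by $E_i$. On $U^+$ they are adjoint to right and left multiplication by $F_i$. We write $\tau^\mu=q^{(2\rho,\mu)}K_{2\mu}$ for $\mu\in P$, and use the same symbol for its value at a character $\lambda$ of $U^0$.

The completion of $U$ by principal degree is
\[
\tU=\prod_{\beta\ge0}U^-U^0U^+_\beta .
\]
We write its elements as $a=\sum_\beta a_\beta$. Evaluating the middle factor at $\lambda$ gives $a_\beta(\lambda)\in U^-\otimes U^+_\beta$.

Finite-dimensional modules $V$ are of type 1 and level zero. The module $V(z)$ is obtained by $E_0\mapsto zE_0$, $F_0\mapsto z^{-1}F_0$. Let $x_b$ and $y^b$ be dual bases of $U^+$ and $U^-$, and let $q^{T}$ act by $K_\mu$ in one factor on vectors of weight $\mu$ in the other. Then
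\[
R=\sum_bx_b\otimes y^b\cdot q^{-T}
\]
is the universal $R$-matrix without its factor $q^{-c\otimes d-d\otimes c}$. On $V(z)\otimes W(w)$ it gives a power series $R_{VW}(z/w)$. We use three known results.

\medskip\noindent
{\bf (I)} \cite{Beck} The imaginary root vectors $H_{i,n}$ ($i\in I$, $n\neq0$), of weight $n\delta$, generate polynomial algebras $H^\pm\subset U^\pm$. Multiplication $U_>\otimes H^+\otimes U_<\to U^+$ is bijective, where $U_>$ and $U_<$ are graded subspaces whose non-scalar weight vectors have strictly positive, respectively strictly negative, classical weight. The same holds for $U^-$.

\medskip\noindent
{\bf (II)} \cite{FR2,FM1} The $H_{i,n}$ commute on $V$. Normalize them so that a monomial $M=\prod Y_{i,a}^{d_{i,a}(M)}$ of the $q$-character $\chi_q(V)$ records the joint eigenvalue $H_{i,n}=\sum_ad_{i,a}(M)a^n$. The map $\chi_q$ is multiplicative. The fundamental module $V_k$ has highest monomial $Y_{k,1}$, and its dual is a shifted fundamental module. For each $i$, $\chi_q(V)$ is a polynomial in the $Y_{j,a}^{\pm1}$ with $j\ne i$ and in the binomials $Y_{i,a}(1+A_{i,aq_i}^{-1})$. The second term of this binomial has weight $\omega_i-\alpha_i$, and equals $Y^{-1}_{i,aq_i^2}$ times a monomial in the $Y_j$, $j\neq i$.

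\medskip\noindent
{\bf (III)} \cite{KT,Da}, see also \cite{FR2}. On $V\otimes W$, $\Delta H_{i,n}$ equals $H_{i,n}\otimes1+1\otimes H_{i,n}$ plus terms lowering the weight in $V$. Moreover $R_{VW}=R^+R^0R^-$, where $R^+-1$ raises and $R^--1$ lowers that weight. The factor $R^0$ is $q^{-T}$ times the exponential of an element of $H^+\otimes H^-$. Its eigenvalue on a pair of monomials is bimultiplicative, and on $(Y_{i,a},Y_{j,b})$ it equals
\begin{equation}\label{R0}
q^{-(\omega_i,\omega_j)}\exp\Big(-\sum_{n>0}\frac{\mu_{ij}(n)}n\Big(\frac{az}{bw}\Big)^n\Big).
\end{equation}
Here $\mu_{ij}(n)=(q_i^n-q_i^{-n})(q_j^n-q_j^{-n})(B(n)^{-1})_{ij}$ with $B(n)_{ij}=q^{n(\alpha_i,\alpha_j)}-q^{-n(\alpha_i,\alpha_j)}$, and $\mu_{ij}(0)=0$. This is symmetric in $i,j$ and odd in $n$. For $sl(N)$ it reduces to (\ref{muA}).

\section{The center of $U_q(\widehat\g)$ at the critical level}\label{s3}

\subsection{Traces and their exchange algebra}

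Let $L_V(z)$ and $\tL_V(z)$ be the images of $R$ and $R_{21}$ in ${\rm End}\,V(z)\otimes U$. Following \cite{RS}, put
\[
M_V(z)=L_V(\gamma z)\tL_V(z),\qquad t_V(z)=\Tr_VK_{-2\rho}M_V(z)=\sum_nt_{V,n}z^{-n}.
\]
The mode $t_{V,n}\in\tU$ has weight $n\delta$. We abbreviate $t_{k,n}=t_{V_k,n}$.

The matrix $M_V(z)$ intertwines the actions on $U\otimes V(z/\gamma)$ and $U\otimes V(\gamma z)$, and $K_{-2\rho}$ identifies $V(q^{-2\kappa}z)$ with $V(z)^{**}$. The partial trace of an intertwiner $U\otimes V\to U\otimes V^{**}$ is central. Hence
\begin{equation}\label{C}
\Tr_VK_{-2\rho}\,C\,M_V(z)\ \mbox{ is central for every module map }\ C:V(\eps)\to V.
\end{equation}
At the critical level we may take $C=1$, which is the theorem of \cite{RS}.

\begin{prop}\label{exch}
At any level, with $x=w/z$,
\begin{equation}\label{prod}
t_V(z)t_W(w)=\Tr K_{-2\rho}\,M_{V(z)\otimes W(w)}\,R_{WV}(x)R_{WV}(\eps x)^{-1}.
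\end{equation}
In particular, $t_V(z)t_W(w)=t_{V(z)\otimes W(w)}(1)$ at the critical level.
\end{prop}

\pf One has $L_{V\otimes W}=L_VL_W$ and $\tL_{V\otimes W}=\tL_W\tL_V$. The Yang--Baxter equation gives
\begin{gather}
R_{VW}L_VL_W=L_WL_VR_{VW},\qquad R_{VW}\tL_W\tL_V=\tL_V\tL_WR_{VW},\label{YB}\\
\tL_V(z)R_{WV}(\gamma x)L_W(w)=L_W(w)R_{WV}(x/\gamma)\tL_V(z).\nonumber
\end{gather}
Therefore $M_VR_{WV}(\gamma^2x)M_W=M_{V\otimes W}R_{WV}(x)$. Write $R_{WV}(\gamma^2x)=\sum a\otimes b$, and use primes for a second copy. The identity $\sum a'a\otimes bS(b')=1$ yields
\[
M_VM_W=\sum a_W\,M_{V\otimes W}R_{WV}(x)\,S(b)_V .
\]
Multiply by $K_{-2\rho}$ and take the trace. Moving $K_{-2\rho}$ to the left of $S(b)$ turns $S(b)$ into $S^{-1}(b)$ and $z$ into $q^{-2\kappa}z$. Since $(1\otimes S^{-1})R=R^{-1}$, and $R_{WV}$ preserves the total weight, (\ref{prod}) follows.\finproof

For $a=\sum ykx\in\tU$, and for $x'\in U^+$, $y'\in U^-$ with weights in $\ZZ\delta$, put $\langle a;x',y'\rangle=\sum(y,x')\,k\,(y',x)\in U^0$. Let $X$ be a matrix preserving weights. The definition of $R$ by dual bases gives
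\begin{equation}\label{coef}
\big\langle\Tr K_{-2\rho}M_V(z)X\,;\,x',y'\big\rangle=\gamma^{\deg x'}\Tr_{V(z)}(\tau^{-1}x'y'X),
\end{equation}
where $\tau^{-1}$ acts as $\tau^{-\mu}$ on the weight $\mu$. In particular, the components with $\beta=0$ of the $t_{k,0}$ are the characters $\Tr_{V_k}\tau^{-1}$. These freely generate $\CC[\tau^P]^{\sf W}$.

\subsection{A Jacobian of $q$-characters}

For $n\ne0$ define a square matrix $D_n$ over the group algebra $\CC[P]$ by
\[
(D_n)_{kj}=\sum_{M\in\chi_q(V_k)}e^{\wt M}\sum_ad_{j,a}(M)\,a^n .
\]

\begin{lem}\label{jac}
$\det D_n=\Delta_n$, where $\Delta_n=e^\rho\prod_{\alpha>0}(1-q_\alpha^{2n}e^{-\alpha})$.
\end{lem}

\pf The map $M\mapsto e^{\wt M}(\sum_ad_{j,a}(M)a^n)_{j\in I}$ is a derivation over the homomorphism $M\mapsto e^{\wt M}$. Fix $i\in I$. The generators listed in (II) have $s_i$-invariant characters. So the rows of $D_n$ are combinations, with $s_i$-invariant coefficients, of the derivatives of $Y_{j,1}$ ($j\neq i$) and of $Y_{i,1}(1+A_{i,q_i}^{-1})$. These derivatives have determinant $e^\rho(1-q_i^{2n}e^{-\alpha_i})$. Since $s_i$ permutes the other positive roots, $f=\det D_n/\Delta_n$ is $s_i$-invariant. Thus $f$ is ${\sf W}$-invariant.

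A polar divisor of $f$ would be a component of $\{e^\alpha=q_\alpha^{2n}\}$ for some $\alpha>0$. Its image under $s_\alpha$ would also be polar, and would lie in $\{e^\alpha=q_\alpha^{-2n}\}$. That set has no common component with $\{\Delta_n=0\}$, because $q$ is not a root of unity. Hence $f\in\CC[P]^{\sf W}$. The highest terms of the rows show that $f$ is $1$ plus terms of strictly negative weight. So $f=1$.\finproof

\subsection{Singular vectors}

For a character $\lambda$ of $U^0$, let $S^-_\beta(\lambda)\subset U^-_{-\beta}$ and $S^+_\beta(\lambda)\subset U^+_\beta$ be the spaces of singular vectors in the left and right Verma modules. Put $\tau_i=\tau^{\alpha_i}$ for $i\in I$, and $\tau_0=\eps\tau^{-\theta}$. In all cases $\tau_i=q_i^2\lambda(K_i)^2$. By (\ref{skew}), both spaces are defined by the equations $r_i'=\tau_iq^{-(\beta,\alpha_i)}r_i$. Equivalently, $\varphi=(y,\cdot)$ and $\psi=(\cdot,x)$ satisfy
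\begin{equation}\label{tw}
\varphi(x'E_i)=\tau_iq^{-(\beta,\alpha_i)}\varphi(E_ix'),\qquad \psi(F_iy')=\tau_iq^{-(\beta,\alpha_i)}\psi(y'F_i).
\end{equation}
Rotating a word completely gives
\begin{equation}\label{cas}
S^\pm_\beta(\lambda)\ne0\quad\Longrightarrow\quad\eps^{\beta_0}\tau^{\bar\beta}=q^{(\beta,\beta)}.
\end{equation}

Let $a\in\tU$ be central, and let $\beta$ be minimal with $a_\beta\neq0$. Take the component $\beta$ of $[E_i,a]=0$ and the component $\beta-\alpha_i$ of $[a,F_i]=0$. They show that
\begin{equation}\label{lead}
a_\beta(\lambda)\in\bigoplus_{\beta'}S^-_{\beta'}(\lambda)\otimes S^+_\beta(\lambda)\qquad\mbox{for all }\lambda.
\end{equation}
Applying (\ref{cas}) at a generic $\lambda$, we see that $\beta$ and every $\beta'$ that occurs are multiples $m\delta$ with $\eps^m=1$.

Now let $c=-\kappa$. For a monomial $A$ in the $t_{k,-n}$ with $n>0$, let $y_A\in U^-U^0$ be its component with $\beta=0$. For a monomial $B$ of degree $m$ in the $t_{k,n}$ with $n>0$, let $x_B\in U^0U^+_{m\delta}$ be its component with $\beta=m\delta$. If $O$ is a polynomial in the zero modes, then $AOB$ has only components $\beta\ge m\delta$, and
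\begin{equation}\label{AOB}
(AOB)_{m\delta}=y_A\,O_0\,x_B .
\end{equation}
The generic part of the next lemma is the theorem of \cite{DE}. We prove it as well, because the argument is needed again in Sect.~\ref{s4}.

\begin{lem}\label{sing}
The vectors $y_A(\lambda)$, for $A$ of degree $-m$, are linearly independent outside a closed set of codimension at least two. For generic $\lambda$ they form a basis of $S^-_{m\delta}(\lambda)$. The same holds for the $x_B(\lambda)$ and $S^+_{m\delta}(\lambda)$.
\end{lem}

\pf By (\ref{prod}) and (\ref{coef}), the functional $(y_A(\lambda),\cdot)$ is $\gamma^m$ times a coefficient of
\[
x\longmapsto\Tr_{V_{k_1}(z_1)\otimes\cdots\otimes V_{k_r}(z_r)}(\tau^{-1}x).
\]
Evaluate this on $\exp\sum_{n>0}u_{i,-n}H_{i,n}$, with indeterminates $u_{i,-n}$. We get a product of $q$-characters, in which $Y_{i,a}$ is replaced by $\tau^{-\omega_i}\exp\sum_{n>0}u_{i,-n}(az)^n$. In the factor belonging to $V_k$, the coefficient of $z^n$ is
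\[
\sum_j(D_n)_{kj}(\tau^{-1})\,u_{j,-n}+\mbox{a polynomial in the $u_{j,-n'}$ with $n'<n$}.
\]
By Lemma \ref{jac}, the monomials in these coefficients are independent whenever $\Delta_n(\tau^{-1})\ne0$ for $1\le n\le m$.

Next restrict the same functionals to $S(H^+)$, which lies in $U^+$ up to powers of $\gamma$. We have $\Tr_Y(\tau^{-1}S(b))=\Tr_{Y^*}(\tau b)$, and duals of fundamental modules are shifted fundamental modules. So the functionals are also independent whenever $\Delta_n(\tau)\neq0$ for $1\le n\le m$. The two exceptional divisors consist of components of $\{\tau^\alpha=q_\alpha^{-2n}\}$ and of $\{\tau^\alpha=q_\alpha^{2n}\}$ respectively, with $\alpha>0$ and $n>0$. They have no component in common, which proves the first assertion.

For $\beta=m\delta$, (\ref{tw}) reads $\varphi(x'x)=\eps^{\deg x}\tau^{\bar\xi}\varphi(xx')$, where $\xi=\wt x$. By (I), $U^+_{m\delta}$ has a basis consisting of a basis of $H^+_{m\delta}$ and of products $xx'$ with $x\in U_>$ non-scalar. Replace each such $xx'$ by $xx'-\eps^{-\deg x}\tau^{-\bar\xi}x'x$, which $\varphi$ annihilates. The determinant of this substitution is a polynomial in the $\tau^{-\alpha_i}$, $i\in I$, with constant term $1$. So for generic $\lambda$, $\varphi$ is determined by its restriction to $H^+_{m\delta}$. The dimension of that space is the number of monomials $A$, which proves the second assertion.

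The proof for the $x_B$ is the same, with $H^-$ and $D_{-n}$.\finproof

The next lemma supplies the Weyl group symmetry.

\begin{lem}\label{weyl}
Let $\eps$ be a root of unity and $i\in I\cup\{0\}$. Let $\lambda$ satisfy $\tau_i=q_i^{2r}$ for an integer $r\ge1$, and put $\lambda'=\lambda q^{-r\bar\alpha_i}$. Let $a$ be central, with only components $\beta\ge m\delta$. If $a_{m\delta}(\lambda)=0$, then $a_{m\delta}(\lambda')\in U^-\otimes U^+E_i$. Moreover, $S^+_{m\delta}(\lambda')\cap U^+E_i=0$ when $r>ma_i$.
\end{lem}

\pf Let $Q$ be the quotient of $U^+$ by $U^+E_i$ and by all $U^+_\beta$ such that $\beta_l>ma_l$ for some $l\neq i$. By the Serre relations it is finite-dimensional. Let $U^0$ act by $\lambda$ on the class $v$ of $1$. The induced module ${\cal N}(\lambda)=U^-\otimes Q$ is a $\tU$-module, and
\[
av=\sum_{j\ge0}a_{m\delta+j\alpha_i}v .
\]
This vector is singular. Indeed $E_iv=0$, and for $l\ne i$ each $a_\beta E_l$ annihilates $v$.

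Suppose that $av\ne0$, and take the smallest $j$ that contributes. By hypothesis $j\geq1$. Modulo larger $j$, this term is singular in a sum of Verma modules of highest weight $\lambda q^{j\bar\alpha_i}$. Since $a$ has classical weight zero, it lies at depths of the form $m'\delta+j\alpha_i$. Then (\ref{cas}) gives $\eps^{m'}q_i^{2j(r+j)}=1$, which is impossible. Hence $av=0$.

The vector $F_i^rv$ has weight $\lambda'$ and satisfies the defining relations of the generator of ${\cal N}(\lambda')$. The resulting map ${\cal N}(\lambda')\to{\cal N}(\lambda)$ sends $y\otimes x$ to $yF_i^r\otimes x$ plus terms of lower weight in $Q$. It is injective because $U^-$ has no zero divisors. Since $aF_i^rv=0$, the element $a$ annihilates the generator of ${\cal N}(\lambda')$. The component in $U^-\otimes Q_{m\delta}$ gives the first assertion.

Finally, let $x=x'E_i^b\in S^+_{m\delta}(\lambda')$ with $x'\notin U^+E_i$ and $1\le b\le ma_i$. Modulo $U^+E_i^b$, $r_i(x)$ is a nonzero multiple of $x'E_i^{b-1}$, and $r_i'(x)\equiv q_i^{-2b}r_i(x)$. At $\lambda'$ we have $\tau_i=q_i^{-2r}$, so $r=b\le ma_i$.\finproof

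\subsection{The center}

\begin{thm}\label{center}
Let $c=-\kappa$. The center of $\tU$ consists of the series
\begin{equation}\label{series}
\sum_{m\ge0}P_m ,
\end{equation}
where $P_m$ is a polynomial in the $t_{k,n}$ ($k\in I$, $n\in\ZZ$) such that, in each of its monomials, the positive indices $n$ add up to $m$. The polynomials $P_m$ are uniquely determined by the sum.
\end{thm}

\pf Such series converge and are central. By (\ref{AOB}) and Lemma \ref{sing}, the first nonzero $P_m$ has a nonzero component $m\delta$. This gives uniqueness.

Let $a$ be central with only components $\beta\ge m\delta$. We shall find $P_m$ such that $(a-P_m)_{m\delta}=0$. All minimal components of a central element lie in $\ZZ\delta$, so $a-P_m$ then has only components $\beta\ge(m+1)\delta$. The theorem follows by induction on $m$.

By (\ref{lead}) and Lemma \ref{sing}, there is a finite expansion
\[
a_{m\delta}(\lambda)=\sum_{A,B}f_{AB}(\lambda)\,y_A(\lambda)\otimes x_B(\lambda)
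\]
with rational functions $f_{AB}$. A pole along a divisor would give a linear relation among the $y_A\otimes x_B$ at its generic point, contradicting Lemma \ref{sing}. Hence $f_{AB}\in U^0$.

Let $\lambda,\lambda'$ be as in Lemma \ref{weyl}, with $r$ large and $\lambda'$ outside the exceptional set of Lemma \ref{sing}. Apply Lemma \ref{weyl} to the central element $a-\sum f_{AB}(\lambda)AB$, in which the $f_{AB}(\lambda)$ are numbers. We obtain
\begin{equation}\label{inv}
f_{AB}(\lambda')=f_{AB}(\lambda).
\end{equation}

Put $K'_\mu=q^{(\rho,\mu)}K_\mu$. Fix $i\in I$ and a number $\xi$ with $\xi^{2e}=1$. The characters with $\lambda(K'_{\alpha_i/e})=\xi q_i^{r/e}$ for some large $r$ are Zariski dense. For them,
\[
\lambda'(K'_\mu)=\xi^{e\langle\mu,\alpha_i^\vee\rangle}\lambda(K'_{s_i\mu}).
\]
So $f_{AB}$ is invariant under all these substitutions. Taking $\xi=1$ gives ${\sf W}$-invariance. Varying $\xi$ shows that only $\mu\in2P$ occur. Thus $f_{AB}\in\CC[\tau^P]^{\sf W}$, and $f_{AB}=(O_{AB})_0$ for a polynomial $O_{AB}$ in the zero modes. By (\ref{AOB}) we can take $P_m=\sum A\,O_{AB}B$.\finproof

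\noindent{\bf Remark:} The series (\ref{series}) also converge in the completion by homogeneous degree, which therefore has the same center. The papers \cite{FR1,FJMR} use a finer topology, given by the left ideals generated by the high modes of $L^-$. These ideals are spanned by their $\beta$-components, so that completion embeds in $\tU$. Each of its central elements is therefore a unique series (\ref{series}). We do not determine which series converge in it.

\subsection{The Poisson structure}

Identify the algebras $\tU$ at different levels through their triangular decompositions. The critical center then carries the usual bracket $\{a,b\}=\frac d{dc}[a,b]\big|_{c=-\kappa}$, which does not depend on how $a$ and $b$ are extended to nearby levels.

Let ${\cal H}$ be the algebra of formal series in variables $u_{i,n}$, $n>0$, with coefficients polynomial in $U^0$ and in the $u_{i,-n}$. Give it the bracket $\{u_{i,n},u_{j,n'}\}=2\hbar\mu_{ij}(n)\delta_{n+n',0}$, with $U^0$ central. The fields $Y_i(z)=\tau^{-\omega_i}\exp\sum_{n\ne0}u_{i,n}z^{-n}$ satisfy
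\begin{equation}\label{heis}
\{Y_i(z),Y_j(w)\}=2\hbar f_{ij}(w/z)Y_i(z)Y_j(w),\qquad f_{ij}(x)=\sum_{n\in\ZZ}\mu_{ij}(n)x^n.
\end{equation}
This is the Heisenberg--Poisson algebra of \cite{FR1,FR2}. Let $\chi_q(V)(z)$ be the image of $\chi_q(V)$ under $Y_{i,a}\mapsto Y_i(az)$. By the $q$-deformed classical ${\cal W}$-algebra ${\cal W}_q(\g)$ we mean the closed subalgebra of ${\cal H}$ generated by the modes of the $\chi_q(V_k)(z)$.

\begin{thm}\label{poisson}
The map
\[
\chi(a)=\Big\langle a\,;\ \exp\sum_{i,\,n>0}\gamma^{-n}u_{i,-n}H_{i,n}\,,\ \exp\sum_{i,\,n>0}u_{i,n}H_{i,-n}\Big\rangle
\]
is an isomorphism of Poisson algebras from the critical center of $\tU$ onto ${\cal W}_q(\g)$. It sends $t_V(z)$ to $\chi_q(V)(z)$.
\end{thm}

\pf The last assertion is (\ref{coef}). By Proposition \ref{exch} and (II), $\chi$ is multiplicative on monomials in the $t_{k,n}$, and hence on the center. The proof of Lemma \ref{sing} shows that $\chi$ sends a nonzero $P_m$ to a series whose lowest degree in the $u_{i,n}$, $n>0$, is exactly $m$. So $\chi$ is injective with closed image, and this image is ${\cal W}_q(\g)$. It remains to compare the brackets of the generators.

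By (\ref{YB}), $M_{V\otimes W}$ and $M_{W\otimes V}$ are conjugate under $R_{VW}$. Their traces against $K_{-2\rho}$ therefore agree at every level. Put $X_{WV}(x)=xR_{WV}'(x)R_{WV}(x)^{-1}$. Differentiating (\ref{prod}) gives
\begin{equation}\label{br}
\{t_V(z),t_W(w)\}=-2\hbar\Big(\Tr K_{-2\rho}M_{V\otimes W}X_{WV}(w/z)-\Tr K_{-2\rho}M_{W\otimes V}X_{VW}(z/w)\Big).
\end{equation}
By (\ref{coef}), we must compute $\Tr(\tau^{-1}bX_{WV})$, where $b\in H^+H^-$ acts on $V\otimes W$. Let $b'$ be its action on $W\otimes V$, and $b_0$ the common block-diagonal part of $b$ and $b'$. With $R_{WV}=R^+R^0R^-$, the relation $bR_{WV}=R_{WV}b'$ becomes
\[
(R^+)^{-1}bR^+\cdot R^0=R^0\cdot R^-b'(R^-)^{-1}.
\]
By (III), the two sides are triangular in opposite directions, so both are block diagonal. Thus $(R^+)^{-1}bR^+=b_0$. Writing $\partial=x\,d/dx$, we get
\[
\Tr(\tau^{-1}bX_{WV})=\Tr\tau^{-1}b_0\Big((R^+)^{-1}\partial R^++\partial\log R^0+R^0\,\partial R^-(R^-)^{-1}(R^0)^{-1}\Big).
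\]
The first and third terms are strictly triangular and contribute nothing. The second is a sum over pairs of monomials, given by (\ref{R0}). The two terms of (\ref{br}) therefore produce the positive and the negative powers of $w/z$ in (\ref{heis}). This proves $\chi\{t_V(z),t_W(w)\}=\{\chi_q(V)(z),\chi_q(W)(w)\}$.\finproof

\section{The center at the other levels}\label{s4}

Let $\g=sl(N)$, and let $\eps$ be a primitive $\ell$-th root of unity. Put
\[
Y_k=V_k(1)\otimes V_k(\eps)\otimes\cdots\otimes V_k(\eps^{\ell-1}).
\]
For $0<j<\ell$ we have $\eps^j\notin q^{\ZZ}$, so the normalized $R$-matrices between these factors are regular and invertible. Their product is an isomorphism $C:Y_k(\eps)\to Y_k$. A normalized $R$-matrix is the identity on the Cartan component of $V_k\otimes V_k$. Hence $C$ fixes $v^{\otimes\ell}$ for each weight vector $v$ of the minuscule module $V_k$. By (\ref{C}), the series
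\begin{equation}\label{cyc}
t_k^{[\ell]}(z)=\Tr K_{-2\rho}\,C\,M_{Y_k}(z)
\end{equation}
is central. By (\ref{lead}), its only nonzero modes $t^{[\ell]}_{k,n}$ have $n\in\ell\ZZ$.

\begin{thm}\label{other}
(a) For any $\g$, if $\eps$ is not a root of unity, the center of $\tU$ is $\CC$.

(b) For $\g=sl(N)$ and $\eps$ of order $\ell$, Theorem \ref{center} holds with the $t_{k,n}$ replaced by the $t^{[\ell]}_{k,n}$, $n\in\ell\ZZ$.
\end{thm}

\pf We first record the effect of the node $0$. If $\tau_0=q_0^{2r}$ and $\lambda'=\lambda q^{r\theta}$, then
\begin{equation}\label{zero}
\lambda'(\tau^\mu)=\eps^{\langle\mu,\theta^\vee\rangle}\lambda(\tau^{s_\theta\mu}).
\end{equation}

(a) By (\ref{lead}), a central element $a$ is determined by $a_0$, and $a_0\in U^0$. It acts on the Verma module of weight $\lambda$ by $a_0(\lambda)$. When $\tau_i=q_i^{2r}$, this module contains the one of weight $\lambda'$, so $a_0$ satisfies (\ref{inv}). As before, $a_0\in\CC[\tau^P]^{\sf W}$. By (\ref{zero}), each $\tau^\mu$ occurring in $a_0$ has $\eps^{\langle w\mu,\theta^\vee\rangle}=1$ for all $w\in{\sf W}$. Hence $\mu=0$.

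(b) Insert the maps $C$ in the proof of Proposition \ref{exch}. Moving $C$ past $S(b)$ replaces $z$ by $\eps z$, which cancels the shift in (\ref{prod}). So a product of traces (\ref{cyc}) is the trace over the tensor product, taken with the tensor product of the maps $C$.

The joint eigenspaces of the $H_{i,n}$ in $Y_k$ are lines, labeled by $\ell$-tuples of monomials of $\chi_q(V_k)$. The map $C$ rotates the labels. Only constant tuples contribute to the trace (\ref{coef}), and their lines are spanned by the vectors $v^{\otimes\ell}$. Therefore $\chi(t_k^{[\ell]}(z))$ is $\chi_q(V_k)$ under the substitution
\[
Y_{i,a}\longmapsto\prod_{j=0}^{\ell-1}Y_i(\eps^jaz)=\tau^{-\ell\omega_i}\exp\Big(\ell\sum_{n\in\ell\ZZ\setminus0}u_{i,n}(az)^{-n}\Big).
\]
The same computation applies to $Y_k^*$ and the transpose of $C$. The independence statement of Lemma \ref{sing} follows as before, now from $\Delta_n(\tau^{\pm\ell})$ with $n\in\ell\ZZ$.

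For generic $\lambda$, a solution $\varphi$ of (\ref{tw}) is still determined by its restriction to $H^+$. There it satisfies $\varphi(bH_{i,n})=\eps^n\varphi(H_{i,n}b)$, so it vanishes on every monomial containing some $H_{i,n}$ with $\ell\nmid n$. This is the dimension bound required in Lemma \ref{sing}.

The proof of Theorem \ref{center} now gives $f_{AB}\in\CC[\tau^P]^{\sf W}$. Lemma \ref{weyl} for $i=0$, together with (\ref{zero}), shows that each $\tau^\mu$ occurring in $f_{AB}$ has $\langle\mu,\alpha^\vee\rangle\in\ell\ZZ$ for all roots $\alpha$. Thus $f_{AB}\in\CC[\tau^{\ell P}]^{\sf W}$. This ring is freely generated by the leading terms $\Tr_{V_k}\tau^{-\ell}$ of the zero modes, which completes the induction.\finproof

\section{The center of $\A_{q,p}(\widehat{sl}(N)_c)$}\label{s5}

Take $\g=sl(N)$ and $e=N$. We realize $V_k$ as the $q$-antisymmetric submodule of $V_1(q^{k-1})\otimes V_1(q^{k-3})\otimes\cdots\otimes V_1(q^{1-k})$. A common rescaling of all spectral parameters changes none of the formulae below.

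\begin{prop}\label{emb}
There is an injective homomorphism $\A\to U[[s]]$, analytic in $c$. Let $\widetilde\A$ be the closure of its image in $\tU[[s]]$. Then:

(i) Modulo $s$, the image contains elements $E_iK_{\mu_i}$ and $F_iK_{\nu_i}$ for every $i$, and the $K_\mu$ for $\mu$ in a sublattice of finite index.

(ii) At $c=-N$, $t^{(k)}(z)$ is mapped to $t_{V_k}(\gamma z)$. In particular its image does not depend on $p$.

(iii) If $\eps$ has order $\ell$, the series (\ref{cyc}) are traces of fused elliptic Lax matrices, and their modes lie in $\widetilde\A$.
\end{prop}

\noindent The proof is given in Appendix B. The algebra $\widetilde\A$ is the completion of $\A$ that we use.

\begin{thm}\label{main}
Let $q$ not be a root of unity, let $c\in\CC$, and put $\eps=q^{2(c+N)}$.

(a) At $c=-N$, every element of the center of $\widetilde\A$ is uniquely a power series in $s$ whose coefficients are series (\ref{series}) in the modes of $t^{(1)},\dots,t^{(N-1)}$, and all such series are central. The center is isomorphic to ${\cal W}_q(sl(N))[[s]]$ as a Poisson algebra. For $i\le j$, with $t^{(0)}=t^{(N)}=1$,
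\begin{align}
\frac1{2\hbar}\{t^{(i)}(z),t^{(j)}(w)\}={}&f_{ij}(w/z)\,t^{(i)}(z)\,t^{(j)}(w)\nonumber\\
&+\sum_{r=1}^{\min(i,N-j)}\delta\Big(\frac{w}{zq^{j-i+2r}}\Big)\,t^{(i-r)}(q^rz)\,t^{(j+r)}(q^{-r}w)\nonumber\\
&-\sum_{r=1}^{\min(i,N-j)}\delta\Big(\frac{wq^{j-i+2r}}z\Big)\,t^{(i-r)}(q^{-r}z)\,t^{(j+r)}(q^{r}w),\label{final}
\end{align}
where $f_{ij}$ is given by (\ref{heis}) and (\ref{muA}).

(b) If $\eps$ has finite order $\ell$, the center has the same description as an algebra, with generators $t^{[\ell]}_{k,n}$, $1\le k<N$, $n\in\ell\ZZ$.

(c) Otherwise the center is $\CC[[s]]$.
\end{thm}

\pf Let ${\cal Z}$ be the center of $\tU$, and let $a\in\tU[[s]]$ commute with $\A$. By (i), the constant term of $a$ has classical weight zero. It therefore commutes with all $K_\mu$, and then, by (i) again, with all $E_i$ and $F_i$. So it lies in ${\cal Z}$. Subtract it, divide by $s$ and repeat. This shows that the centralizer of $\A$ is ${\cal Z}[[s]]$. By Theorems \ref{center} and \ref{other} and by (ii) and (iii), ${\cal Z}[[s]]\subset\widetilde\A$. Hence ${\cal Z}[[s]]$ is the center of $\widetilde\A$.

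The embedding is analytic in $c$, so the bracket on the critical center is that of Theorem \ref{poisson}. Put $\Lambda_a(z)=Y_a(zq^{a-1})Y_{a-1}(zq^a)^{-1}$, with $Y_0=Y_N=1$. Then
\[
\chi_q(V_k)(z)=\sum_{a_1<\dots<a_k}\Lambda_{a_1}(zq^{k-1})\Lambda_{a_2}(zq^{k-3})\cdots\Lambda_{a_k}(zq^{1-k}).
\]
The brackets of these sums under (\ref{heis}) were computed in \cite{FR1}. With the arguments centered as here, they are (\ref{final}).\finproof

\noindent{\bf Remark:} The first line of (\ref{final}) is the bracket found in \cite{AFRS}, in the sector $k=0$, and in \cite{AFR}. Those computations treat the $R$-matrices as meromorphic functions, and so do not detect terms supported at their poles. In (\ref{br}) the two terms are expanded in opposite domains, and this produces the $\delta$-terms. In $\widetilde\A$ no choice of sector remains.

\section{Conclusions}

The center of the completed elliptic algebra is now known at every level, and at $c=-N$ it is exactly the classical $q$-${\cal W}_N$ algebra. The nome $p$ enters the Lax matrix but drops out of the center. Three restrictions remain: $q$ is not a root of unity, $p$ is a formal parameter, and the completion is by degree. For $\g\ne sl(N)$, we have not treated the levels at which $\eps$ is a root of unity other than $1$.

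\appendix
\section*{Appendix A: The twist}
\setcounter{section}{1}\setcounter{equation}{0}

We follow the infinite product construction of \cite{JKOS}, with an additional Cartan factor of the kind used in \cite{ESS}. This factor reproduces the $p\to0$ limit of Belavin's matrix, which is a Cartan twist of the standard trigonometric matrix \cite{FIR}. Because of this change we include the proof of the cocycle identity.

We use the principal gradation. Thus $V(\zeta)=\CC^N$ has $E_i=\zeta e_{i,i+1}$ and $F_i=\zeta^{-1}e_{i+1,i}$, and $W(\zeta)$ denotes the principal rescaling of a module $W$. Put $\widehat K_\mu=\eta^{-(\mu,\rho)}K_\mu$, and define $\widehat T$ like $T$, using $\widehat K$. The rotation
\[
\varpi:\ E_i\mapsto E_{i-1},\quad F_i\mapsto F_{i-1},\quad\widehat K_\mu\mapsto\widehat K_{\varpi\mu}
\]
acts on $V(\zeta)$ by conjugation with $h$. Set
\[
\cR_k(a)=(\varpi^k\otimes1)\Big(\sum_ba^{{\rm ht}\,x_b}x_b\otimes y^b\cdot q^{-\widehat T}\Big),\qquad
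Z_k=\Big(\frac{\varpi^{k+1}}{1-\varpi}\otimes1\Big)\widehat T .
\]
Then $Z_{k-1}-Z_k=(\varpi^k\otimes1)\widehat T$. Since $\varpi/(1-\varpi)=-\frac1N\sum_{k=1}^Nk\varpi^k$ on weights, only $K_\mu$ with $\mu\in\frac1NP$ occur.

In the tensor products below, at most one factor is $U$ and the others are finite-dimensional. Let $\eta_j$ be the value of $\eta$ in the $j$-th factor. The properties of the universal $R$-matrix, together with its invariance under $\varpi\otimes\varpi$, give
\begin{gather}
(\Delta\otimes1)\cR_k(a)=\cR_k^{13}(a)\cR_k^{23}(a\eta_1),\qquad
(1\otimes\Delta)\cR_k(a)=\cR_k^{13}(a)\cR_k^{12}(a/\eta_3),\nonumber\\
\cR_k^{12}(a)\cR_{k+l}^{13}(ab/\eta_2)\cR_l^{23}(b)=\cR_l^{23}(b)\cR_{k+l}^{13}(ab\eta_2)\cR_k^{12}(a).\label{YBk}
\end{gather}
Define
\[
G(\sigma)=\lim_{K\to\infty}\ \prod_{1\le k\le K}^{\longrightarrow}\cR_k(\sigma^k\eta_1^{2k-1}\eta_2)\cdot q^{-Z_K},\qquad F(\sigma)=G(\sigma)^{-1}.
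\]
The limit exists $\sigma$-adically, because the $k$-th factor is $q^{Z_k-Z_{k-1}}$ modulo $\sigma^k$.

\begin{lem}\label{cocycle}
$F^{12}(\sigma)\,(\Delta\otimes1)F(\sigma)=F^{23}(\sigma\eta_1^2)\,(1\otimes\Delta)F(\sigma)$.
\end{lem}

\pf Put
\begin{gather*}
A_k=\cR_k^{12}(\sigma^k\eta_1^{2k-1}\eta_2),\qquad B_l=\cR^{23}_l(\sigma^l\eta_1^{2l}\eta_2^{2l-1}\eta_3),\qquad
C_{n,j}=\cR_n^{13}(\sigma^n\eta_1^{2n-1}\eta_2^{2j-1}\eta_3),\\
P_k=\lim_{L\to\infty}\ \prod_{1\le l\le L}^{\longrightarrow}(C_{k+l,l}B_l)\cdot q^{-Z^{13}_{k+L}-Z_L^{23}}.
\end{gather*}
Then $P_0=(\Delta\otimes1)G$, and the $k$-th factor of $(1\otimes\Delta)G$ is $C_{k,1}A_k$. Equation (\ref{YBk}) reads $B_lC_{k+l,l+1}A_k=A_kC_{k+l,l}B_l$, and $A_k$ commutes with $Z^{13}_{k+L}+Z^{23}_L$. Hence $P_{k-1}A_k=C_{k,1}A_kP_k$, and
\[
P_0\,A_1\cdots A_K\,q^{-Z_K^{12}}=(C_{1,1}A_1)\cdots(C_{K,1}A_K)\;P_K\,q^{-Z^{12}_K}.
\]
The element $X_l=Z_K^{12}+Z^{13}_{K+l}$ commutes with $B_l$. Modulo $\sigma^K$ we therefore have $C_{K+l,l}B_l\equiv q^{-X_{l-1}}B_l\,q^{X_l}$. The product telescopes to $P_Kq^{-Z_K^{12}}\equiv q^{-X_0}G^{23}(\sigma\eta_1^2)$. Letting $K\to\infty$ gives
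\[
(\Delta\otimes1)G(\sigma)\cdot G^{12}(\sigma)=(1\otimes\Delta)G(\sigma)\cdot G^{23}(\sigma\eta_1^2),
\]
and we take inverses.\finproof

On $V(\zeta)\otimes V(\zeta')$, with $x=\zeta/\zeta'$, one has $\cR_0(1)=q^{1/N-1}\nu(x^N)r(x)$, where
\[
r(x)=\sum_ie_{ii}\otimes e_{ii}+\sum_{i\ne j}\frac{q(1-x^N)\,e_{ii}\otimes e_{jj}+(1-q^2)\,x^{(j-i)\bmod N}e_{ij}\otimes e_{ji}}{1-q^2x^N}.
\]
Since $r_{21}(1/x)^{-1}=r(x)$, the matrix $F^{21}(s)\cR_0(1)F(s)^{-1}$ is the scalar factor of (\ref{bR}) times the ordered product
\[
\prod_{k\in\ZZ}^{\longrightarrow}q^{(\frac1N-1){\rm sgn}\,k}\,h_1^kr(s^kx)h_1^{-k},
\]
regularized at both ends by the Cartan factors above. For small $s$ this product converges to a meromorphic function with the poles and symmetries required of $\br$. Shifting $k$ gives the second relation in (\ref{bel}), and $r(1)=P_{12}$ gives the third. Hence
\begin{equation}\label{isR}
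F^{21}(s)\,\cR_0(1)\,F(s)^{-1}=\bR(x).
\end{equation}

\section*{Appendix B: Proof of Proposition \ref{emb}}
\setcounter{section}{2}\setcounter{equation}{0}

{\bf The homomorphism.} For a finite-dimensional module $W$, let $l(\zeta)$ and $\tilde l(\zeta)$ be the images of $\cR_0(1)$ and of its flip in ${\rm End}\,W(\zeta)\otimes U$. Twisting the full universal $R$-matrix by $F(s^*)$ gives $\bL_W(\zeta)$ times the shift $\zeta\mapsto\zeta/\eta$, where
\[
\bL_W(\zeta)={\sf a}(\zeta)\,{\sf b}(\zeta),\qquad{\sf a}(\zeta)=F_{U,W(\zeta)}(s^*),\qquad{\sf b}(\zeta)=l(\zeta)\,G_{W(\zeta/\eta),U}(s^*).
\]
Apply Lemma \ref{cocycle} with $U$ in each of the three positions. This gives
\begin{equation}\label{fus}
\bL_W\bL_{W'}=F_{WW'}(s)\,\bL_{W\otimes W'}\,F_{WW'}(s^*)^{-1}.
\end{equation}
Together with (\ref{isR}), it proves the first relation (\ref{RLL}) for $\bL=\bL_V$. The coefficient of $\zeta^{-n}$ in $\bL$ is divisible by $s^n$, and the condition $n\equiv j-i$ holds.

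Iterating (\ref{fus}) gives $\bL_1\cdots\bL_k=J(s)\bL_{V\otimes\cdots\otimes V}J(s^*)^{-1}$, where $J$ is the iterated twist. At the points $\zeta_j$, the submodule $V_k$ is the intersection of the kernels of the $r_{j,j+1}(q^{2/N})$. So $J$ maps it onto the intersection of the kernels of the $\br_{j,j+1}(q^{2/N})$, which is $\Lambda^k\CC^N$. For $k=N$ the submodule is trivial, and the $q$-determinant is a constant in $1+s\CC[[s]]$. After rescaling $\bL$ we obtain a homomorphism $\A\to U[[s]]$.

For tensor powers of $V$, the product formulae give
\begin{equation}\label{rec}
{\sf b}(\zeta)=l(\zeta)\,h\,{\sf b}(s^*\zeta)\,h^{-1},\qquad h\,{\sf a}(s\zeta)\,h^{-1}={\sf a}(\zeta)\,\tilde l(\eta\zeta)^{-1}.
\end{equation}
Modulo $s$, the matrices $\bL$ and $\bL^-$ are thus $q^{Z_0^{21}}l(\zeta)q^{-Z_0}$ and $q^{Z_0^{21}}\tilde l(\eta\zeta)^{-1}q^{-Z_0}$. Their modes of degree $\pm1$ are the $F_i$ and $E_i$ times Cartan elements. Their diagonal zero modes generate the $K_\mu$ with $\mu\in2(1-\varpi)^{-1}P$. This proves (i).

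\medskip\noindent
{\bf Injectivity.} Since $\A$ is separated and the target has no $s$-torsion, it suffices to show that $\A/s\A\to U$ is injective. In (\ref{RLL}), substitute $\zeta\to s\zeta$ and then $\zeta'\to s\zeta'$. Each coefficient is only multiplied by a power of $s$. Since $\A$ has no $s$-torsion, we obtain the mixed relation and the relations for $\bL^-$. Modulo $s$, the mixed relation gives $\A/s\A={\cal B}^+{\cal B}^-$, where ${\cal B}^+$ and ${\cal B}^-$ are generated by the modes of $\bL$ and $\bL^-$. These two algebras share the commutative algebra ${\cal B}^0$ of zero modes, which maps injectively to $U^0$.

We now use the $RLL$ presentation of the Borel subalgebras \cite{DF,FM2}. It states that the algebra generated by a power series matrix in $\zeta^{\pm1}$, with invertible diagonal constant term and $n\equiv j-i$, subject to the $RLL$ relation for $r$ and to $q$-determinant $1$, is $U^\mp\CC[K_P]$.

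The relations of ${\cal B}^\pm$ use $q^{Z_0^{21}}rq^{-Z_0}$ in place of $r$. This amounts to twisting the product by a bicharacter of the row and column weights, which only rescales monomials. So the part of ${\cal B}^\pm$ of principal degree $n$ is generated over ${\cal B}^0$ by $\dim U^\mp_n$ elements. By (i), their images span $U^\mp_n$ over the fraction field of $U^0$, and so they form a basis. The triangular decomposition of $U$ now shows that the map on ${\cal B}^+{\cal B}^-$ is injective.

\medskip\noindent
{\bf The traces.} Put
\[
m_W(\zeta)=l(\eta^2\zeta)\tilde l(\eta\zeta),\qquad\bM_W(\zeta)={\sf a}(\eta^2\zeta)\,m_W(\zeta)\,{\sf a}(\zeta)^{-1}.
\]
By (\ref{rec}), the factors ${\sf b}$ cancel in $\bL(\eta^2\zeta)\bL^-(\zeta)^{-1}$, and this product equals $\bM_V(\zeta)$. By (\ref{fus}), the product of Lax matrices in (\ref{tk}) equals $J(s)\bM_{V\otimes\cdots\otimes V}J(s)^{-1}$. The same holds for arbitrary ratios of the spectral parameters.

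Let $W$ be a submodule of a tensor product of vector modules, and let $C:W(\eta^2\zeta)\to W(q^{-2}\zeta)=W(\zeta)^{**}$ be a module map. We claim that
\begin{equation}\label{same}
\Tr C\,\bM_W=\Tr C\,m_W .
\end{equation}
The operator $Cm_W$ is an intertwiner $U\otimes W\to U\otimes W^{**}$. So conjugating $Cm_W\otimes1$ by $F_{U,W}F_{U\otimes W,W^*}$ gives $C\bM_W\otimes1$. By Lemma \ref{cocycle}, the conjugating factor equals $F_{W,W^*}(s)F_{U,W\otimes W^*}$. Composing with the evaluation and coevaluation maps, we find
\[
\Tr Cm_W=\Tr QC\bM_W,\qquad Q=vS(v)^{-1},\qquad v=\sum fS(f'),
\]
where $F(s)=\sum f\otimes f'$ is taken at level zero.

At level zero, $F$ is an ordinary twist, fixed by $S^2\otimes S^2$. Hence $F\Delta(Q)F^{-1}=Q\otimes Q$ \cite[\S2.3]{Maj}. The element $Q$ has principal degree zero and is fixed by $\varpi$. On $V$ it therefore commutes with $g$ and $h$, and acts by a scalar $\alpha\in1+s\CC[[s]]$. It acts by $\alpha^k$ on a $k$-fold tensor product. Evaluating on the trivial submodule for $k=N$ gives $\alpha^N=1$, so $\alpha=1$. This proves (\ref{same}).

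Finally, conjugation by $\zeta^\rho$ converts the principal gradation to the homogeneous one. It turns $\Tr Cm_W(\zeta)$ into the trace (\ref{C}) at $z=\gamma\zeta^N$. Taking $W=V_k$ and $C=1$ gives (ii), and taking $W=Y_k$ gives (iii).\finproof

\begin{thebibliography}{99}
\bibitem{AFR} J. Avan, L. Frappat, E. Ragoucy, {\em Elliptic deformation of ${\cal W}_N$-algebras}, SciPost Phys. 6 (2019); arXiv:1810.11410.
\bibitem{AFR2} J. Avan, L. Frappat, E. Ragoucy, {\em On abelianity lines in elliptic $W$-algebras}, SIGMA 16 (2020) 094.
\bibitem{AFRS} J. Avan, L. Frappat, M. Rossi, P. Sorba, {\em Deformed ${\cal W}_N$ algebras from elliptic $sl(N)$ algebras}, Commun. Math. Phys. 199 (1999); math.QA/9801105.
\bibitem{Beck} J. Beck, {\em Convex bases of PBW type for quantum affine algebras}, Commun. Math. Phys. 165 (1994).
\bibitem{Bel} A. Belavin, {\em Dynamical symmetry of integrable quantum systems}, Nucl. Phys. B 180 (1981).
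\bibitem{Da} I. Damiani, {\em La $R$-matrice pour les alg\`ebres quantiques de type affine non tordu}, Ann. Sci. \'Ec. Norm. Sup. 31 (1998).
\bibitem{DE} J. Ding, P. Etingof, {\em Center of a quantum affine algebra at the critical level}, Math. Res. Lett. 1 (1994); hep-th/9403064.
\bibitem{DF} J. Ding, I. Frenkel, {\em Isomorphism of two realizations of quantum affine algebra $U_q(\widehat{gl}(n))$}, Commun. Math. Phys. 156 (1993).
\bibitem{ESS} P. Etingof, T. Schedler, O. Schiffmann, {\em Explicit quantization of dynamical $r$-matrices for finite dimensional semisimple Lie algebras}, J. Amer. Math. Soc. 13 (2000).
\bibitem{FF} B. Feigin, E. Frenkel, {\em Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).
\bibitem{FIJKMY} O. Foda, K. Iohara, M. Jimbo, R. Kedem, T. Miwa, H. Yan, {\em An elliptic quantum algebra for $\widehat{sl}_2$}, Lett. Math. Phys. 32 (1994); hep-th/9403094.
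\bibitem{FIR} L. Frappat, D. Issing, E. Ragoucy, {\em The quantum determinant of the elliptic quantum algebra $\A_{q,p}(\widehat{gl}_N)$}, J. Phys. A 51 (2018).
\bibitem{FJMR} L. Frappat, N. Jing, A. Molev, E. Ragoucy, {\em Higher Sugawara operators for the quantum affine algebras of type $A$}, Commun. Math. Phys. 345 (2016).
\bibitem{FM1} E. Frenkel, E. Mukhin, {\em Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Commun. Math. Phys. 216 (2001).
\bibitem{FM2} E. Frenkel, E. Mukhin, {\em The Hopf algebra ${\rm Rep}\,U_q\widehat{gl}_\infty$}, Selecta Math. 8 (2002).
\bibitem{FR1} E. Frenkel, N. Reshetikhin, {\em Quantum affine algebras and deformations of the Virasoro and ${\cal W}$-algebras}, Commun. Math. Phys. 178 (1996); q-alg/9505025.
\bibitem{FR2} E. Frenkel, N. Reshetikhin, {\em The $q$-characters of representations of quantum affine algebras and deformations of ${\cal W}$-algebras}, Contemp. Math. 248 (1999); math/9810055.
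\bibitem{HLZ} Y. Hu, Z. Li, J. Zhang, {\em Central elements and determinantal identities in the elliptic quantum algebra $\A_{q,p}(\widehat{gl}_N)$}, arXiv:2607.11455.
\bibitem{Jan} J. C. Jantzen, {\em Lectures on Quantum Groups}, Amer. Math. Soc. (1996).
\bibitem{JKOS} M. Jimbo, H. Konno, S. Odake, J. Shiraishi, {\em Quasi-Hopf twistors for elliptic quantum groups}, Transform. Groups 4 (1999); q-alg/9712029.
\bibitem{JLM} N. Jing, M. Liu, A. Molev, {\em Quantum Sugawara operators in type $A$}, arXiv:2212.11435.
\bibitem{Kac} V. Kac, {\em Laplace operators of infinite-dimensional Lie algebras and theta functions}, Proc. Natl. Acad. Sci. USA 81 (1984).
\bibitem{KT} S. Khoroshkin, V. Tolstoy, {\em The universal $R$-matrix for quantum untwisted affine Lie algebras}, Funct. Anal. Appl. 26 (1992).
\bibitem{KM} S. Ko\v zi\'c, A. Molev, {\em Center of the quantum affine vertex algebra associated with trigonometric $R$-matrix}, arXiv:1611.06700.
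\bibitem{Maj} S. Majid, {\em Foundations of Quantum Group Theory}, Cambridge University Press (1995).
\bibitem{RS} N. Reshetikhin, M. Semenov-Tian-Shansky, {\em Central extensions of quantum current groups}, Lett. Math. Phys. 19 (1990).
\end{thebibliography}

\end{document}
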